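\documentclass[10pt,leqno]{amsart}
\usepackage{amssymb}
\numberwithin{equation}{section}
\newtheorem{theo}{Theorem}[section]
\newtheorem{prop}[theo]{Proposition}
\newtheorem{lem}[theo]{Lemma}
\newtheorem{defin}[theo]{Definition}
\newcommand\R{\mathbb R}
\newcommand\C{\mathbb C}
\newcommand\EE{\mathcal E}
\newcommand\TT{\mathcal T}
\newcommand\PP{\mathcal P}
\newcommand\KK{\mathcal K}
\newcommand\LL{\mathcal L}
\newcommand\Sch{\mathcal S}
\newcommand\eps{\varepsilon}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Op}{Op}
\DeclareMathOperator{\Tp}{Tp}
\DeclareMathOperator{\dv}{div}

\begin{document}

\title[Anharmonic quantum Fokker--Planck equation]
{On the anharmonic quantum Fokker--Planck equation:\\
relaxation uniformly in Planck's constant}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We consider the Caldeira--Leggett (quantum Fokker--Planck) equation in Lindblad
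form, with a smooth confining potential of polynomial growth which need not be
convex or close to harmonic. We prove that solutions converge exponentially fast,
in trace norm, to a unique stationary state, with constants independent of
$\hbar$. The result holds when the Lindblad inequality is strict, with a fixed
margin, and without this restriction when $\hbar$ is small. We deduce that the
classical limit is valid uniformly for all times. Finally, we prove global
exponential stability for the repulsive Wigner--Poisson--Fokker--Planck system at
weak coupling.
\end{abstract}

\maketitle
\tableofcontents

\noindent\textbf{Keywords}: quantum Brownian motion, Lindblad equation, spectral
gap, classical limit.

\smallskip
\noindent\textbf{AMS Subject Classification}: 35B40, 35Q40, 35Q84, 81S22, 82C10.

\section{Introduction}

We study the long-time behaviour of a quantum particle which moves in a potential
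$V$ and exchanges energy with a heat bath. The standard Markovian model of this
situation goes back to Caldeira and Leggett \cite{CL}. It is used to describe
decoherence, escape from metastable wells and transport in semiconductors. The
unknown is a density operator $\rho$ on $L^2(\R^d)$, which we identify with its
kernel $\rho(x,y)$. It solves
\begin{equation}\label{eq:QFP}
\partial_t\rho=\LL_0\rho+\Theta[V]\rho,\qquad
\Theta[V]\rho:=-\frac i\hbar[V,\rho],
\end{equation}
where
\[
\LL_0=\frac{i\hbar}2(\Delta_x-\Delta_y)-\frac\gamma2(x-y)\cdot(\nabla_x-\nabla_y)
-\frac D{\hbar^2}|x-y|^2+\delta\,(\nabla_x+\nabla_y)^2 .
\]
Here $\gamma>0$ is the friction, and $D>0$ and $\delta>0$ are the diffusion
coefficients in momentum and in position. The Wigner function $w$ of $\rho$ is
defined by
\begin{equation}\label{eq:wig}
\tilde\rho(x,\eta):=\rho\Big(x+\frac{\hbar\eta}2,x-\frac{\hbar\eta}2\Big)
=\int w(x,\xi)\,e^{i\eta\cdot\xi}\,d\xi .
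\end{equation}
On $w$, the operator $\LL_0$ acts as
$-\xi\cdot\nabla_x+\gamma\dv_\xi(\xi\,\cdot)+D\Delta_\xi+\delta\Delta_x$. As
$\hbar,\delta\to0$ one formally obtains the Kramers equation
\begin{equation}\label{eq:Kr}
\partial_tf+\xi\cdot\nabla_xf=\dv_\xi\big((\nabla V+\gamma\xi)f\big)+D\Delta_\xi f .
\end{equation}

We fix $d,\gamma,D$, and let $\hbar,\delta\in(0,1]$ vary subject to the Lindblad
inequality \cite{Lin,Di}
\begin{equation}\label{eq:Lind}
\nu:=D-\frac{\hbar^2\gamma^2}{16\,\delta}\ \ge0,
\end{equation}
which makes the evolution preserve positivity. In the physical derivations
$\delta$ is of order $\hbar^2$. The textbook model with a single jump operator
\cite{BP} is the case $\nu=0$. We assume that $V\ge0$ is smooth, that $V$ and each
of its derivatives grow at most polynomially, and that for some $c,C>0$
\begin{equation}\label{eq:V}
V\ge c|x|^2-C,\qquad x\cdot\nabla V\ge cV-C,\qquad
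(\Delta V)_+=o(V)\ \text{ as }|x|\to\infty .
\end{equation}
Up to an additive constant, this covers every nonconstant polynomial with positive
definite leading form, such as the quartic double well. It also covers
$|x|^2/2+V_0$ for every $V_0\in C_b^\infty$, however large.

Does \eqref{eq:QFP} relax exponentially fast for such potentials, as
\eqref{eq:Kr} does? Three features make the question difficult. The stationary
state is not the Gibbs state, and there is no formula for it. The Wigner function
changes sign, so the phase space equation has no maximum principle. Finally, the
compactness given by the uncertainty principle is lost as $\hbar\to0$, which is the
regime where the model is derived.

We answer the question positively, with a rate independent of $\hbar$. The only
parameters left out are those with $\nu=0$ and $\hbar$ not small. Two consequences
follow: a classical limit valid for all times, and the global stability of the
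equation coupled to a weak Coulomb mean field.

\subsection{Overview of earlier work}
The Cauchy problem, including the Coulomb mean field, was studied by Arnold,
L\'opez, Markowich and Soler \cite{ALMS} and by Arnold and Sparber \cite{AS}. For
harmonic $V$, the Wigner function solves a classical Fokker--Planck equation, and
exponential convergence was proved by Sparber, Carrillo, Dolbeault and Markowich
\cite{SCDM}. For subquadratic perturbations of the harmonic potential, Arnold,
Fagnola and Neumann \cite{AFN} obtained a stationary state and, when $\nu>0$,
convergence without a rate. The closest result to ours is due to Arnold, Gamba,
Gualdani, Mischler, Mouhot and Sparber \cite{AGG}. They prove exponential
convergence for $V=|x|^2/2+\lambda V_0$, with $V_0$ smooth and bounded, $\lambda$
\emph{small} and $\hbar=1$. We remove the smallness, allow superquadratic growth,
and make the constants independent of $\hbar$. We know of no earlier rate for large
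anharmonicities, and of no stability theorem for the confined Coulomb problem. For
the classical equation \eqref{eq:Kr}, see \cite{MSH,HN}.

The idea that a bath prolongs the quantum--classical correspondence beyond the
Ehrenfest time $|\log\hbar|$ was put forward by Zurek and Paz \cite{ZP}. Rigorous
versions are due to Hern\'andez, Ranard and Riedel \cite{HRR}, Galkowski and
Zworski \cite{GZ} and Li \cite{Li}. These works allow general jump operators and
much weaker noise than ours. They require Hamiltonians of at most quadratic growth,
and their error bounds grow with time. For \eqref{eq:QFP} we obtain bounds which do
not depend on time.

Our plan is taken from the work of Mischler, Qui\~ninao and Touboul \cite{MQT} on
the kinetic FitzHugh--Nagumo equation, another hypoelliptic mean-field model with
an unknown stationary state. Building on \cite{GMM}, they split the generator,
compare the two semigroups by Duhamel's formula, and use hypoelliptic smoothing.
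Confinement and positivity then give a spectral gap for the uncoupled equation, and
a weak coupling is treated as a perturbation.

Their positivity step uses a Krein--Rutman theorem on Banach lattices and a strong
maximum principle. Neither is available for density operators. We replace the first
by an operator version of Harris' theorem, whose proof adapts that of Hairer and
Mattingly \cite{HM} (see also \cite{CM}). We replace the second by an operator
Harnack inequality, Proposition~\ref{prop:Harnack}, which is the main new
ingredient. Its classical model is Wang's inequality \cite{Wa}, proved for kinetic
equations by Guillin and Wang \cite{GW}. Its proof uses a $2\times2$ matrix of
operators, as do the two-sided master equations of \cite{GM}.

\subsection{Organization of the paper}
Section~\ref{sec:main} states the results and proves two abstract tools.
Section~\ref{sec:evol} constructs the semigroup. Section~\ref{sec:split} proves the
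Harnack inequality and the spectral gap. Section~\ref{sec:NL} treats the nonlinear
equation, and Section~\ref{sec:open} lists what remains open. The classical limit
is proved in Appendix~\ref{app}.

\section{Summary of the main results}\label{sec:main}

\subsection{Functional spaces and norms}
Let $\TT$ be the space of self-adjoint trace class operators on $L^2(\R^d)$, with
norm $\|\cdot\|_1$. A \emph{state} is an element $\rho\ge0$ of $\TT$ with
$\tr\rho=1$. A linear map is called \emph{positive} if it preserves nonnegative
operators. A positive trace preserving map is a contraction of $\TT$.

With $p=-i\hbar\nabla$, we define, as sums of quadratic forms,
\[
N=|p|^2+|x|^2,\qquad K=1+\tfrac14|p|^2+\tfrac14|p+\gamma x|^2+V .
\]
By \eqref{eq:V}, $c(1+N+V)\le K\le C(1+|p|^2+V)$ uniformly in $\hbar$. The energy
space is
\[
\EE=K^{-1/2}\,\TT\,K^{-1/2},\qquad \|Y\|_\EE=\|K^{1/2}YK^{1/2}\|_1 .
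\]
For a state, $\|\rho\|_\EE=\tr K\rho$. Taking the positive and negative parts of
$K^{1/2}YK^{1/2}$, we can write any $Y\in\EE$ as
\begin{equation}\label{eq:dec}
Y=Y_1-Y_2,\qquad Y_1,Y_2\ge0,\qquad \tr K(Y_1+Y_2)=\|Y\|_\EE .
\end{equation}
Elements of $\EE$ have kernels in $H^1(\R^{2d})$. An operator is called
\emph{Schwartz} if its kernel belongs to $\Sch(\R^{2d})$. Finite rank Schwartz
states are dense among the states of $\TT$, and among those of $\EE$.

For $z=(z_1,z_2)\in\R^{2d}$, the phase space translation
\begin{equation}\label{eq:tau}
(\tau_z\rho)(x,y)=e^{iz_2\cdot(x-y)/\hbar}\rho(x-z_1,y-z_1)
\end{equation}
is a unitary conjugation. Let $\pi_0$ be the ground state of $N$. The Husimi
function of $\rho$ and the mixture of coherent states with density $f$ are
\[
h_\rho(z)=(2\pi\hbar)^{-d}\tr(\rho\,\tau_z\pi_0),\qquad
\Tp f=\int f(z)\,\tau_z\pi_0\,dz .
\]
These maps exchange states and probability densities, and are contractions between
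$\TT$ and $L^1$. We write $\Op f$ for the operator whose Wigner function is $f$.
Finally, $\PP_t$ is the Markov semigroup of the Langevin diffusion, acting on
densities, so that $\PP_tf$ solves \eqref{eq:Kr}.

\subsection{Main results}
Conditions \eqref{eq:Lind} and \eqref{eq:V} are assumed throughout.

\begin{defin}
A finite energy solution is a function $\rho\in C([0,\infty);\TT)$, locally bounded
in $\EE$, whose kernel solves \eqref{eq:QFP} in the sense of distributions.
\end{defin}

\begin{theo}\label{th:wp}
Each $\rho\in\EE$ is the initial value of a unique finite energy solution
$S(t)\rho$. The maps $S(t)$ form a strongly continuous semigroup on $\EE$, which
extends to a positive trace preserving semigroup on $\TT$. There are $c_0,B>0$,
depending only on $d,V,\gamma,D$, such that for every state
\begin{equation}\label{eq:Lyap}
\tr KS(t)\rho\le e^{-c_0t}\tr K\rho+B(1-e^{-c_0t}).
\end{equation}
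\end{theo}

The central result is the following.

\begin{theo}\label{th:gap}
There is $\hbar_0>0$, depending only on $d,V,\gamma,D$, with the following
property. Let $\nu_0>0$ and assume that
\begin{equation}\label{eq:H}
\nu\ge\nu_0\qquad\text{or}\qquad\hbar\le\hbar_0 .
\end{equation}
Then there are $C,\lambda>0$, depending only on $d,V,\gamma,D,\nu_0$, such that
\begin{equation}\label{eq:gap}
\|S(t)Y\|_\EE\le Ce^{-\lambda t}\|Y\|_\EE\qquad
\text{for all }t\ge0\text{ and }Y\in\EE\text{ with }\tr Y=0 .
\end{equation}
There is a unique stationary state $\rho_\infty$. Every state $\rho$ converges to
it in $\TT$, and
\[
\|S(t)\rho-\rho_\infty\|_\EE\le Ce^{-\lambda t}\tr K\rho .
\]
\end{theo}

The next theorem is the classical limit. Note that $\delta\to0$ forces
$\hbar\to0$, by \eqref{eq:Lind}.

\begin{theo}\label{th:cl}
Assume \eqref{eq:H}.

\emph{(i)} For every bounded subset $\mathfrak B$ of $\Sch(\R^{2d})$ there is
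$C_{\mathfrak B}$, independent of $\hbar$ and $\delta$, such that
\[
\sup_{t\ge0}\|S(t)\Op f-\Op\PP_tf\|_\EE\le C_{\mathfrak B}\,\delta
\qquad\text{for }0\le f\in\mathfrak B .
\]
In particular $\|\rho_\infty-\Op f_\infty\|_\EE\le C\delta$, where $f_\infty$ is
the probability density proportional to $e^{-\gamma(|\xi|^2/2+V)/D}$.

\emph{(ii)} For all $R,t_0>0$,
\[
\sup_{t\ge t_0}\|S(t)\rho-\Tp(\PP_th_\rho)\|_1\longrightarrow0
\qquad\text{as }\delta\to0,
\]
uniformly over the states with $\tr K\rho\le R$.
\end{theo}

In the physical scaling, the error in (i) is $O(\hbar^2)$. Part (ii) applies to
arbitrary states of bounded energy, including superpositions of distant wave
packets.

For the last result we take $d=3$. We write $n_\rho$ for the position density of
$\rho$, and $\Phi_\rho=|x|^{-1}*n_\rho$. The Wigner--Poisson--Fokker--Planck system
is \eqref{eq:QFP} with the potential $V+\eps\Phi_\rho$. In integral form it reads
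\begin{equation}\label{eq:NL}
\rho_t=S(t)\rho_0+\eps\int_0^tS(t-s)\,\Theta[\Phi_{\rho_s}]\rho_s\,ds .
\end{equation}

\begin{theo}\label{th:NL}
Assume \eqref{eq:H} and $d=3$. There are $\eps_0,C,\lambda'>0$, depending only on
$V,\gamma,D,\nu_0$, such that the following holds for $0\le\eps\le\eps_0\hbar^2$.
For every state $\rho_0\in\EE$, equation \eqref{eq:NL} has a unique solution in
$C([0,\infty);\EE)$, and each $\rho_t$ is a state. There is a unique stationary
state $G_\eps$ in $\EE$, and
\[
\|\rho_t-G_\eps\|_\EE\le Ce^{-\lambda't}\tr K\rho_0 .
\]
\end{theo}

\subsection{Conventions and two abstract tools}
Unless otherwise stated, $c$ and $C$ depend only on $d,V,\gamma,D,\nu_0$ and on the
quantities shown as subscripts. A bounded perturbation is always added to a
propagator by means of the Dyson series.

\begin{lem}\label{lem:pert}
Consider a strongly continuous positive propagator on $\TT$, or on $2\times2$
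matrices of Hilbert--Schmidt operators. Let $t\mapsto\Phi_t\in L^\infty(\R^d;\R)$
be continuous. The propagator obtained by adding $\Theta[\Phi_t]$, entrywise in the
matrix case, is positive. On $\TT$, it preserves the trace if the original one
does.
\end{lem}

\begin{proof}
Put $J_m(t)Y=e^{-i\Phi_t/m\hbar}Ye^{i\Phi_t/m\hbar}$. As $m\to\infty$,
$m(J_m(t)-\mathrm{Id})\to\Theta[\Phi_t]$ in operator norm, locally uniformly in
$t$. The propagator perturbed by $m(J_m-\mathrm{Id})$ is $e^{-m(t-s)}$ times a
Dyson series of positive maps. Positivity passes to the limit. The last claim holds
because commutators have zero trace.
\end{proof}

\begin{prop}\label{prop:Harris}
Let $T$ be a positive trace preserving map on $\TT$. Let $q,\alpha\in(0,1)$, $B>0$
and $R=4B/(1-q)$. Assume that, for all states,
\begin{enumerate}
\item[(a)] $\tr KT\rho\le q\tr K\rho+B$;
\item[(b)] $\|T\rho_1-T\rho_2\|_1\le2(1-\alpha)$ whenever
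$\tr K\rho_1,\tr K\rho_2\le R$.
\end{enumerate}
Then $\|T^mY\|_\EE\le Cq_1^m\|Y\|_\EE$ for all traceless $Y\in\EE$, where $C$ and
$q_1<1$ depend only on $q,\alpha,B$.
\end{prop}

\begin{proof}
Choose $\beta>0$ with $2\sqrt{2\beta R}+\beta R\le\alpha$. Let $\|\cdot\|_\beta$ be
defined like $\|\cdot\|_\EE$, with $K_\beta=1+\beta K$ in place of $K$. Then
$\beta\|Y\|_\EE\le\|Y\|_\beta\le(1+\beta)\|Y\|_\EE$. We show that $T$ strictly
contracts this norm on traceless operators. By \eqref{eq:dec} for $K_\beta$ and by
homogeneity, we may assume that $Y=\rho_1-\rho_2$, with states $\rho_1,\rho_2$ such
that
\[
\|Y\|_\beta=2+\beta e,\qquad e:=\tr K(\rho_1+\rho_2).
\]
If $e\ge R$, then (a) gives
\[
\|TY\|_\beta\le2+\beta(qe+2B)\le2+\beta\frac{1+q}2e
\le\frac{2+\beta R(1+q)/2}{2+\beta R}\,\|Y\|_\beta .
\]
If $e\le R$, put $\sigma_j=T\rho_j$, so that $\tr K(\sigma_1+\sigma_2)\le R$. Write
$K_\beta^{1/2}=1+E$, where $E^2\le\beta K$. By the Cauchy--Schwarz inequality,
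$\|E\sigma_j\|_1\le(\tr E^2\sigma_j)^{1/2}$. Hence, by (b),
\[
\|TY\|_\beta\le\|\sigma_1-\sigma_2\|_1
+\sum_{j=1}^2\big(2\|E\sigma_j\|_1+\tr E^2\sigma_j\big)
\le2-\alpha\le\Big(1-\frac\alpha2\Big)\|Y\|_\beta .\qedhere
\]
\end{proof}

\section{Analysis of the evolution equation}\label{sec:evol}

\subsection{The Gaussian part}
For $k=(k_1,k_2)\in\R^{2d}$, let $W(k)=e^{i(k_1\cdot x+k_2\cdot p)}$. The
characteristic function of an operator is
\[
\chi_\rho(k)=\tr\rho W(k)=\int w(z)e^{ik\cdot z}\,dz .
\]
Up to a constant factor, $\rho\mapsto\chi_\rho$ is unitary from the
Hilbert--Schmidt class onto $L^2(\R^{2d})$. The translation $\tau_z$ multiplies
$\chi_\rho$ by $e^{ik\cdot z}$. The maps $\rho\mapsto h_\rho$ and $\Tp$ both
multiply characteristic functions by $e^{-\hbar|k|^2/4}$. Put
\[
A_t(x,\xi)=\Big(x+\frac{1-e^{-\gamma t}}\gamma\,\xi,\ e^{-\gamma t}\xi\Big),\qquad
Q(k)=\delta|k_1|^2+D|k_2|^2 .
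\]
Let $a(t)\in\C^{2d}$ be a continuous, possibly \emph{complex}, drift. The
propagator $U_a(t,s)$ of $\partial_tw=\LL_0w-a\cdot\nabla_zw$ is
\begin{equation}\label{eq:U}
\chi(k)\longmapsto\chi(k^s)\exp\int_s^t\big(-Q(k^r)+ia(r)\cdot k^r\big)\,dr,
\qquad k^r:=A_{t-r}^{T}k .
\end{equation}
The dot product is bilinear. Since $Q$ is positive definite, $U_a$ is a strongly
continuous propagator on the Hilbert--Schmidt class. It preserves Schwartz
operators. We write $S_0(t)=U_0(t,0)$.

For $k\in\C^{2d}$, let
$\mathfrak m(k)=2\delta|k_1|^2+2D|k_2|^2+\hbar\gamma\operatorname{Im}(k_1\cdot\bar k_2)$.
We shall use the inequality
\begin{equation}\label{eq:m}
\mathfrak m(k)\ge2\nu_*|k_2-i\theta k_1|^2\qquad\text{for all }k\in\C^{2d},
\end{equation}
with one of two choices of $(\theta,\nu_*)$:
\[
\text{(I)}\quad\theta=0,\ \nu_*=\nu_0,\ \text{ if }\nu\ge\nu_0;
\qquad\qquad
\text{(II)}\quad\theta=\frac{\hbar\gamma}{4D},\ \nu_*=D .
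\]
For (I), \eqref{eq:m} follows by minimizing over $k_1$. For (II), the difference of
the two sides is $2(\delta-D\theta^2)|k_1|^2$, which is nonnegative by
\eqref{eq:Lind}. Thus (II) is always allowed, and with this choice no constant
depends on $\nu_0$.

The next proof extends the usual argument for quasi-free maps \cite{DVV}.

\begin{lem}\label{lem:block}
Let $F(t)\in\C^d$ be continuous and let $a=(i\theta F,F)$. The propagator
\[
(R_{jl})_{j,l\in\{0,1\}}\longmapsto
\Big(\exp\Big(\frac{jl}{2\nu_*}\int_s^t|F|^2\Big)\,
U_{ja+l\bar a}(t,s)R_{jl}\Big)_{j,l\in\{0,1\}}
\]
is positive on $2\times2$ matrices of Hilbert--Schmidt operators.
\end{lem}

\begin{proof}
By density we may take Schwartz entries. Let
$\omega(k,k')=k_1\cdot k_2'-k_2\cdot k_1'$. On $\{0,1\}\times\R^{2d}$ consider the
kernel
\[
\Gamma(j,k;l,k'):=\tr\big(W(k)R_{jl}W(k')^*\big)
=e^{-i\hbar\omega(k,k')/2}\chi_{R_{jl}}(k-k').
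\]
If $R\ge0$, this kernel is positive semidefinite. The converse also holds. Indeed,
one then has $\sum\tr(B_jR_{jl}B_l^*)\ge0$ for $B_j=\int b_j(k)W(k)\,dk$ with
$b_j\in\Sch$, and these $B_j$ include all rank one Schwartz operators.

Let $\Gamma'$ be the kernel associated with the image of $R$. Since
$\omega(k^r,k'^r)=e^{-\gamma(t-r)}\omega(k,k')$, we have
$\omega(k,k')=\omega(k^s,k'^s)+\gamma\int_s^t\omega(k^r,k'^r)\,dr$. Formula
\eqref{eq:U} then gives
\[
\Gamma'(j,k;l,k')=\Gamma(j,k^s;l,k'^s)\,\varphi(j,k)\,\overline{\varphi(l,k')}\,
\exp\int_s^tH_r(j,k^r;l,k'^r)\,dr .
\]
Here $\varphi(j,k)=\exp\int_s^t(-Q(k^r)+ij\,a\cdot k^r)\,dr$ and, with $a$ and $F$
evaluated at time $r$,
\[
H_r(j,k;l,k')=2\delta k_1\cdot k_1'+2Dk_2\cdot k_2'-\frac{i\hbar\gamma}2\omega(k,k')
+il\,\bar a\cdot k-ij\,a\cdot k'+\frac{jl|F|^2}{2\nu_*}.
\]
This kernel is bilinear in $(j,k)$ and $(l,k')$. The associated Hermitian form on
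$\C\times\C^{2d}$ is
\[
\mathfrak m(k)+2\operatorname{Re}\big(i\,\bar j\,\bar F\cdot(k_2-i\theta k_1)\big)
+\frac{|j|^2|F|^2}{2\nu_*},
\]
which is nonnegative by \eqref{eq:m}. Sums, products and hence exponentials of
positive semidefinite kernels are positive semidefinite. So $\Gamma'$ is positive
semidefinite.
\end{proof}

In particular $S_0(t)$ is positive. It preserves the trace $\chi_\rho(0)$ of
Schwartz operators. By density, it is a strongly continuous, positive and trace
preserving semigroup on $\TT$.

\subsection{A priori bounds}
Let $\zeta$ be smooth, concave and nondecreasing, with $\zeta(s)=s$ on $[0,1]$ and
$\zeta$ constant on $[2,\infty)$. For $n\ge1$, put $V_n=n\zeta(V/n)$. Then
$V_n\in C_b^\infty$ and $V_n\uparrow V$. The derivatives of $V_n$ are polynomially
bounded, uniformly in $n$.

Let $S_n(t)$ be obtained by adding $\Theta[V_n]$ to $S_0$. It is positive and trace
preserving by Lemma~\ref{lem:pert}. It also preserves Schwartz operators, because
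$S_0(t)$ and $\Theta[V_n]$ are bounded for each of the kernel norms
$\sum_{|\alpha|+|\beta|\le m}\|(x,y)^\alpha\partial^\beta\rho\|_{L^2}$. Let $K_n$
be $K$ with $V$ replaced by $V_n$.

\begin{lem}\label{lem:en}
For every state $\rho\in\EE$,
\[
\tr K_nS_n(t)\rho+c\int_0^t\tr\big(|p|^2+\zeta'(V/n)V\big)S_n(s)\rho\,ds
\le\tr K\rho+Ct .
\]
\end{lem}

\begin{proof}
By density and lower semicontinuity we may assume that $\rho$ is Schwartz. Then
$\tr K_nS_n(t)\rho=\int\KK_nw_t$, where
$\KK_n=1+\frac14|\xi|^2+\frac14|\xi+\gamma x|^2+V_n$. We have
\[
V_n(x+\hbar\eta/2)-V_n(x-\hbar\eta/2)=\hbar\eta\cdot\nabla V_n(x)+O(|\eta|^3).
\]
So $\Theta[V_n]$ acts as $\nabla V_n\cdot\nabla_\xi$ when tested against a function
which is quadratic in $\xi$. Integration by parts gives
\[
\frac d{dt}\int\KK_nw_t=\int\Big(-\frac\gamma2|\xi|^2-\frac\gamma2x\cdot\nabla V_n
+\delta\Delta V_n+dD+\frac{d\delta\gamma^2}2\Big)w_t .
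\]
By the concavity of $\zeta$ and \eqref{eq:V},
\[
-\frac\gamma2x\cdot\nabla V_n+\delta\Delta V_n
\le\zeta'(V/n)\Big(-\frac\gamma2x\cdot\nabla V+(\Delta V)_+\Big)
\le C-c\,\zeta'(V/n)V .
\]
This inequality between functions of $x$ may be integrated against $w_t$, whose
position marginal is a probability density.
\end{proof}

\subsection{Uniqueness and existence of the solution}

\begin{proof}[Proof of Theorem~\ref{th:wp}]
\emph{Step 1. Uniqueness.} Let $\rho$ be a finite energy solution with $\rho(0)=0$.
Let $\phi\in C_c^\infty(\R^{2d};[0,1])$ equal $1$ near $0$, and put
$\phi_R=\phi(\cdot/R)$. Locally in time, $\phi_R\rho$ is bounded in $H^1$ and its
time derivative is bounded in $H^{-1}$. We may therefore test \eqref{eq:QFP}
against $\phi_R^2\bar\rho$. The potential term is purely imaginary, and
$(x-y)\cdot(\nabla_x-\nabla_y)\phi_R^2$ is bounded uniformly in $R$. Hence
\[
\frac d{dt}\|\phi_R\rho\|_{L^2}^2\le C\|\rho\|_{L^2}^2+\frac CR\|\rho\|_{H^1}^2 .
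\]
We integrate in time and let $R\to\infty$. Gronwall's lemma gives $\rho=0$.

\emph{Step 2. Existence.} Let $\rho\in\EE$ be a state. Since $K_n\ge cN$,
Lemma~\ref{lem:en} bounds $\tr NS_n(t)\rho$ uniformly in $n$, for bounded $t$. As
$N$ has compact resolvent, these states lie in a compact subset of $\TT$. On that
set the norm topology agrees with the topology of distributions, for which the
equation gives equicontinuity in $t$. So a subsequence converges in $\TT$, locally
uniformly in $t$, to a solution $\rho_t$ of \eqref{eq:QFP}.

Both $V_n$ and $\zeta'(V/n)V$ increase to $V$. By lower semicontinuity and
$K\le C(1+|p|^2+V)$, the energy $E(t)=\tr K\rho_t$ satisfies
\begin{equation}\label{eq:int}
E(t)+c_0\int_0^tE\le E(0)+c_0Bt
\end{equation}
for some $c_0,B>0$. By Step 1 the whole sequence converges. By \eqref{eq:dec} and
density, $S_n(t)$ converges strongly on $\TT$ to a positive trace preserving
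semigroup $S(t)$.

\emph{Step 3. Estimates in $\EE$.} Inequality \eqref{eq:int} may be started at any
time. Thus $E(t)+c_0\int_0^t(E-B)$ is nonincreasing, and so is $e^{c_0t}(E(t)-B)$.
This proves \eqref{eq:Lyap}. By \eqref{eq:dec}, $S(t)$ is bounded on $\EE$
uniformly in $t$. As $t\to0$, the nonnegative operators $K^{1/2}\rho_tK^{1/2}$
converge weakly to $K^{1/2}\rho K^{1/2}$. Their traces converge as well, by
\eqref{eq:Lyap} and lower semicontinuity. They therefore converge in trace norm,
which is the strong continuity.
\end{proof}

\section{The splitting and the spectral gap}\label{sec:split}

It remains to check condition (b) of Proposition~\ref{prop:Harris}. Over a short
time the potential has little effect, because $S_0$ is regularizing. Over the same
time the bath can, with a small weight, translate a state by any given vector of
phase space. Two states of bounded energy become almost equal when they are averaged
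over large translations, and so their evolutions must overlap.

\subsection{Properties of the splitting}
For a continuous path $X$ in $\R^d$, let $S_n^X(t,s)$ be the propagator obtained by
adding $\Theta[V_n(\cdot+X(t))]$ to $S_0$, and put $S_n^X(t)=S_n^X(t,0)$. It is
positive and trace preserving.

\begin{prop}[Harnack inequality]\label{prop:Harnack}
Let $0<t\le1$ with $\theta^2\le t$. Let $z\in\R^{2d}$ and $\ell=|z_1|+t|z_2|$.
There are a continuous path $X:[0,t]\to\R^d$ and a number $I\ge0$, with
\begin{equation}\label{eq:cost}
|X|\le C(1+\theta/t)^2\ell,\qquad I\le Ct^{-3}(1+\theta/t)^2\ell^2,
\end{equation}
such that for all $n\ge1$ and all $0\le\rho\in\TT$
\begin{equation}\label{eq:Harnack}
\begin{pmatrix}
S_n(t)\rho&\tau_zS_n^X(t)\rho\\[2pt]
\tau_zS_n^X(t)\rho&e^I\tau_{2z}S_n^{2X}(t)\rho
\end{pmatrix}\ge0 .
\end{equation}
The same holds with $V_n$ replaced by $0$.
\end{prop}

\begin{proof}
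\emph{Step 1. The control.} We look for $F$ such that the solution $Z=(X,P)$ of
\begin{equation}\label{eq:ode}
\dot X=P+i\theta F,\qquad\dot P=-\gamma P+F,\qquad Z(0)=0,
\end{equation}
has a real position $X$ at all times and ends at $Z(t)=z$. The momentum $P$ is
allowed to be complex at intermediate times. Write
$\partial_\gamma=\frac d{ds}+\gamma$. For a real path $u$, set
\[
X=(1+\theta^2\partial_\gamma^2)u,\qquad P=(1-i\theta\partial_\gamma)\dot u,\qquad
F=\partial_\gamma P .
\]
The two differential equations in \eqref{eq:ode} then hold. Take for $u$ the
polynomial of degree at most five with $u(0)=\dot u(0)=\ddot u(0)=0$ and
\[
u(t)=\frac{z_1-\theta^2\gamma z_2}{1+\theta^2\gamma^2},\qquad\dot u(t)=z_2,\qquad
\ddot u(t)=-\gamma z_2 .
\]
Then $Z(0)=0$ and $Z(t)=z$. Since $\theta^2\le t$, rescaling to $[0,1]$ gives
$|u^{(m)}|\le Ct^{-m}\ell$ for $m\le3$. Hence $|X|\le C(1+\theta^2/t^2)\ell$ and
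$|F|\le Ct^{-2}(1+\theta/t)\ell$. So \eqref{eq:cost} holds with
$I=\frac1{2\nu_*}\int_0^t|F|^2$.

\emph{Step 2. Positivity.} Add $\Theta[V_n]$ to the propagator of
Lemma~\ref{lem:block}. Apply the result to the nonnegative matrix whose four
entries equal $\rho$. By Lemma~\ref{lem:pert}, the matrix $(R_{jl})$ obtained at
time $t$ is nonnegative.

\emph{Step 3. Identification of the entries.} Fix $j,l$, and put $b=ja+l\bar a$ and
$Z'=jZ+l\bar Z$. The position component of $Z'$ is the real path $(j+l)X$. Define
$\tau_{Z'(s)}$ by \eqref{eq:tau}, on those Hilbert--Schmidt operators for which the
result is Hilbert--Schmidt. It multiplies the characteristic function by
$e^{ik\cdot Z'(s)}$. By \eqref{eq:ode},
\[
Z'(s')=A_{s'-s}Z'(s)+\int_s^{s'}A_{s'-r}b(r)\,dr .
\]
For $Y$ in the domain of $\tau_{Z'(s)}$, formulas \eqref{eq:U} and \eqref{eq:tau}
therefore give
\begin{align*}
U_b(s',s)\,\tau_{Z'(s)}Y&=\tau_{Z'(s')}\,S_0(s'-s)Y,\\
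\Theta[V_n]\,\tau_{Z'(s)}Y&=\tau_{Z'(s)}\,\Theta\big[V_n(\cdot+(j+l)X(s))\big]Y .
\end{align*}
These are pointwise identities, between characteristic functions and between
kernels respectively. Their left-hand sides are Hilbert--Schmidt, so the domain
conditions on the right are met.

Starting from $\tau_{Z'(0)}=\mathrm{Id}$, we apply them successively to each
integrand of the Dyson series. The last translation, $\tau_{(j+l)z}$, is an
isometry and can be taken out of the series. We obtain
$R_{jl}=e^{jlI}\tau_{(j+l)z}S_n^{(j+l)X}(t)\rho$.
\end{proof}

Without the potential, the proposition contains the smoothing property of $S_0$.

\begin{lem}\label{lem:smooth}
Let $M=(1+|x|^2)^{m/2}$. Let $\rho\ge0$ be Schwartz, and put $\sigma=S_0(s)\rho$,
where $0<s\le1$ and $\theta^2\le s$. Then for $1\le j\le d$
\[
\hbar^{-1}\|M[x_j,\sigma]M\|_1\le Cs^{-1/2}(1+\theta/s)\tr M^2\sigma .
\]
\end{lem}

\begin{proof}
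Apply \eqref{eq:Harnack} at time $s$, with zero potential and $z=(0,z_2)$. Subtract
the first row from the second, and then the first column from the second. This
gives
\[
\begin{pmatrix}\sigma&\tau_z\sigma-\sigma\\
\tau_z\sigma-\sigma&e^I\tau_{2z}\sigma-2\tau_z\sigma+\sigma\end{pmatrix}\ge0 .
\]
Multiply each entry by $M$ on both sides. A nonnegative matrix satisfies
$\|R_{01}\|_1^2\le\tr R_{00}\,\tr R_{11}$, and translations in momentum do not
change $\tr M^2\sigma$. Hence
\[
\|M(\tau_z\sigma-\sigma)M\|_1\le(e^I-1)^{1/2}\tr M^2\sigma,\qquad
I\le Cs^{-1}(1+\theta/s)^2|z_2|^2 .
\]
Divide by $|z_2|$ and let $z_2\to0$ along the $j$-th axis.
\end{proof}

Let $\Pi_\Lambda$ be the spectral projection of $N$ on $[0,\Lambda]$. For
$\rho\ge0$ with $\tr\rho\le1$, the Cauchy--Schwarz inequality gives
\begin{equation}\label{eq:cut}
\|\rho-\Pi_\Lambda\rho\Pi_\Lambda\|_1\le2\|(1-\Pi_\Lambda)\rho\|_1
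\le2(\Lambda^{-1}\tr N\rho)^{1/2}.
\end{equation}
Each $x_j$ and each $p_j$ maps the range of $\Pi_\Lambda$ into that of
$\Pi_{\Lambda+2}$, with norm at most $\sqrt\Lambda$. It follows that
\begin{equation}\label{eq:mom}
\Big|\int z^\alpha w(z)\,dz\Big|\le C_{\alpha,\Lambda}
\quad\text{for the Wigner function $w$ of $\Pi_\Lambda\rho\Pi_\Lambda$.}
\end{equation}

\begin{lem}\label{lem:short}
Let $\theta\le1$ and $t\le1$. Let $\rho\ge0$ with $\tr\rho\le1$, and let $X$ be a
continuous path with $|X|\le L$. Then for all $n\ge1$ and $\Lambda\ge1$
\[
\|S_n^X(t)\rho-S_0(t)\rho\|_1\le4(\Lambda^{-1}\tr N\rho)^{1/2}
+C_{\Lambda,L}\big(t^{1/2}+\theta^{1/3}\big).
\]
The first term can be omitted if $\rho=\Pi_\Lambda\rho\Pi_\Lambda$.
\end{lem}

\begin{proof}
By \eqref{eq:cut} and contractivity, we may assume that
$\rho=\Pi_\Lambda\rho\Pi_\Lambda$. Then $\sigma_s=S_0(s)\rho$ is Schwartz. With
$v_s=V_n(\cdot+X(s))$, Duhamel's formula gives
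\[
\|S_n^X(t)\rho-\sigma_t\|_1
=\Big\|\int_0^tS_n^X(t,s)\,\Theta[v_s]\sigma_s\,ds\Big\|_1
\le\int_0^t\|\Theta[v_s]\sigma_s\|_1\,ds .
\]
The kernel of $[v_s,\sigma_s]$ is
$\sum_jg_j(x,y)\,(M[x_j,\sigma_s]M)(x,y)$, where
\[
g_j(x,y)=\frac1{M(x)M(y)}\int_0^1\partial_jv_s\big(rx+(1-r)y\big)\,dr .
\]
Fix the integer $m$ in the definition of $M$, depending only on $d$ and $V$, so
large that $\|g_j\|_{H^{d+1}(\R^{2d})}\le C_L$ and $v_s\le C_LM$. The Fourier
transform of $g_j$ then has $L^1$ norm at most $C_L$. Multiplying a kernel by
$e^{i(k_1\cdot x+k_2\cdot y)}$ preserves the trace norm. So multiplication by $g_j$
has norm at most $C_L$ on the trace class.

Since $M^2$ is a polynomial, \eqref{eq:U} and \eqref{eq:mom} give
$\tr M^2\sigma_s\le C_\Lambda$. By Lemma~\ref{lem:smooth},
\[
\|\Theta[v_s]\sigma_s\|_1\le C_{\Lambda,L}\big(s^{-1/2}+\theta s^{-3/2}\big)
\qquad\text{for }\theta^{4/3}<s\le t .
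\]
The integral over this range is at most $C_{\Lambda,L}(t^{1/2}+\theta^{1/3})$. For
$s\le\theta^{4/3}$ we use the direct bound
$\|\Theta[v_s]\sigma_s\|_1\le C_{\Lambda,L}/\hbar$. Its contribution is at most
$C_{\Lambda,L}\theta^{1/3}$, because $\theta\le\hbar\gamma/(4D)$.
\end{proof}

\subsection{Spectral gap in the uncoupled case}

\begin{lem}\label{lem:overlap}
For each $R>0$ there are $\theta_0,\alpha\in(0,1)$, independent of $\hbar$ and
$\delta$, with the following property. If $\theta\le\theta_0$, then
\[
\|S(1)\rho_1-S(1)\rho_2\|_1\le2(1-\alpha)
\]
for all states with $\tr K\rho_1,\tr K\rho_2\le R$.
\end{lem}

\begin{proof}
Let $t\in(0,1)$, to be chosen in Step 2, and put $\sigma_j=S_0(t)\rho_j$. By
\eqref{eq:U}, $\tr N\rho_j$ and $\tr N\sigma_j$ are at most a constant $R'$, which
depends on $R$ but not on $t$.

\emph{Step 1. Averaging over translations.} Let $\psi_s$ be the centred Gaussian
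density on $\R^{2d}$ with covariance $s\,\mathrm{Id}$. For $s>1$, a comparison of
characteristic functions shows that
\[
\int\tau_z\sigma_j\,\psi_s(z)\,dz=\Tp(\psi_{s-\hbar}*h_{\sigma_j}).
\]
We have $\int|z|^2h_{\sigma_j}=\tr N\sigma_j+d\hbar$, and
$\|\psi_r(\cdot-z)-\psi_r\|_{L^1}\le|z|/\sqrt r$. Hence
\[
\Big\|\int\tau_z(\sigma_1-\sigma_2)\,\psi_s(z)\,dz\Big\|_1
\le2\Big(\frac{R'+d}{s-1}\Big)^{1/2}.
\]
Fix $s$ so that this is at most $1/8$. Then fix $L_1$ so that
$\int_{|z|>L_1}\psi_s\le1/8$.

Let $\Pi$ be any orthogonal projection. The function
$z\mapsto\tr\Pi\tau_z\sigma_1+\tr(1-\Pi)\tau_z\sigma_2$ is continuous and at most
$2$, and its $\psi_s$-average is at least $7/8$. So there is $z$ with $|z|\le L_1$
such that
\begin{equation}\label{eq:58}
\tr\Pi\tau_z\sigma_1+\tr(1-\Pi)\tau_z\sigma_2\ge\tfrac58 .
\end{equation}

\emph{Step 2. Choice of the time.} Suppose that $\theta\le t$ and $|z|\le L_1$.
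The path in Proposition~\ref{prop:Harnack} then satisfies $|X|\le L:=CL_1$, a bound
independent of $t$. Moreover $I\le I_0:=CL_1^2t^{-3}$. Choose $\Lambda$ with
$4(R'/\Lambda)^{1/2}\le1/16$. Then choose $t$ with
$C_{\Lambda,L}(t^{1/2}+t^{1/3})\le1/16$, and put $\theta_0=t$. For
$\theta\le\theta_0$, Lemma~\ref{lem:short} gives
$\|S_n^X(t)\rho_j-\sigma_j\|_1\le1/8$. With \eqref{eq:58},
\begin{equation}\label{eq:38}
\tr\Pi\tau_zS_n^X(t)\rho_1+\tr(1-\Pi)\tau_zS_n^X(t)\rho_2\ge\tfrac38 .
\end{equation}

\emph{Step 3. Conclusion.} Taking the trace of each entry of \eqref{eq:Harnack}
against $\Pi$ gives a nonnegative scalar matrix. Therefore
\[
\big(\tr\Pi\tau_zS_n^X(t)\rho_1\big)^2\le e^{I_0}\tr\Pi S_n(t)\rho_1 .
\]
The same holds for $1-\Pi$ and $\rho_2$. By \eqref{eq:38},
\[
\tr\Pi S_n(t)\rho_1+\tr(1-\Pi)S_n(t)\rho_2\ge\tfrac9{128}e^{-I_0}=:\alpha .
\]
The minimum of the left-hand side over $\Pi$ is
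$1-\frac12\|S_n(t)(\rho_1-\rho_2)\|_1$. We let $n\to\infty$ and apply the
contraction $S(1-t)$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{th:gap}]
By \eqref{eq:Lyap}, $T=S(1)$ satisfies condition (a) of
Proposition~\ref{prop:Harris} with $q=e^{-c_0}$. Let $R=4B/(1-q)$. Take $\theta_0$
from Lemma~\ref{lem:overlap} with choice (II), and put
$\hbar_0=4D\theta_0/\gamma$. This number does not depend on $\nu_0$.

Condition (b) follows from Lemma~\ref{lem:overlap}, with choice (II) if
$\hbar\le\hbar_0$ and with choice (I) if $\nu\ge\nu_0$. Since $S(t)$ is uniformly
bounded on $\EE$, Proposition~\ref{prop:Harris} gives \eqref{eq:gap}.

For a state $\rho\in\EE$, apply \eqref{eq:gap} to $S(s)\rho-\rho$, for all $s\ge0$.
It shows that $S(t)\rho$ is Cauchy in $\EE$ as $t\to\infty$. The limit
$\rho_\infty$ is a stationary state, and $\tr K\rho_\infty\le B$. The last estimate
of the theorem is \eqref{eq:gap} for $Y=\rho-\rho_\infty$. By density and
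contractivity, every state converges to $\rho_\infty$ in $\TT$. This also proves
uniqueness.
\end{proof}

\section{Stability of the stationary state in the weak coupling regime}\label{sec:NL}

In this section $d=3$ and $0\le\eps\le\hbar^2$.

\subsection{Global solutions and an absorbing set}
Each $Y\in\EE$ can be written as $\sum\mu_m|\psi_m\rangle\langle\psi_m|$, with
$\sum|\mu_m|\,\|K^{1/2}\psi_m\|^2=\|Y\|_\EE$. The density and the current
\[
n_Y=\sum\mu_m|\psi_m|^2\in W^{1,1}\cap L^3,\qquad
J_Y=\sum\mu_m\operatorname{Re}(\bar\psi_m\,p\psi_m)\in L^1
\]
depend linearly and continuously on $Y$. Hardy's inequality
$\int|\psi(y)|^2|x-y|^{-2}dy\le4\hbar^{-2}\|p\psi\|^2$ gives
\[
\|\Phi_Y\|_\infty+\hbar\|\nabla\Phi_Y\|_\infty\le C\hbar^{-1}\|Y\|_\EE .
\]
For a state it also gives $\|\Phi_\rho\|_\infty\le C\hbar^{-1}(\tr K\rho)^{1/2}$.
Since $\|K^{1/2}\Phi K^{-1/2}\|\le C(\|\Phi\|_\infty+\hbar\|\nabla\Phi\|_\infty)$,
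we obtain
\begin{equation}\label{eq:bil}
\|\Theta[\Phi_Y]Y'\|_\EE\le C\hbar^{-2}\|Y\|_\EE\|Y'\|_\EE .
\end{equation}
By Picard iteration, \eqref{eq:NL} has a unique maximal solution in $\EE$. It
depends continuously on $\rho_0$, and it is global if it remains bounded. If
$\rho_0$ is a state, so is $\rho_t$, by Lemma~\ref{lem:pert} with the potential
$\eps\Phi_{\rho_t}$.

\begin{lem}\label{lem:abs}
For every state $\rho_0\in\EE$ the solution is global, and
\[
\tr K\rho_t\le C_1\big(e^{-c_1t}\tr K\rho_0+1\big).
\]
\end{lem}

\begin{proof}
We write $n,J,\Phi$ for the quantities attached to $\rho_t$, and $E=\tr K\rho_t$.
As $s\downarrow0$,
\begin{equation}\label{eq:inc}
\rho_{t+s}=S(s)\rho_t+s\,\eps\,\Theta[\Phi]\rho_t+o(s)\qquad\text{in }\EE .
\end{equation}
From $[p,\Phi]=-i\hbar\nabla\Phi$, and after symmetrizing the Coulomb integral,
\[
\tr K\Theta[\Phi]\rho_t=-\int\nabla\Phi\cdot J-\frac\gamma2\int x\cdot\nabla\Phi\,n
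=-\int\nabla\Phi\cdot J+\frac\gamma4\int\Phi n .
\]
By \eqref{eq:Lyap}, the upper right derivative of $E$ therefore satisfies
\begin{equation}\label{eq:dE}
\frac{d^+E}{dt}\le c_0(B-E)-\eps\int\nabla\Phi\cdot J+\frac{\eps\gamma}4\int\Phi n .
\end{equation}

We next show that, for $\phi\in C_c^\infty(\R^3)$,
\begin{equation}\label{eq:cont}
\int\phi\,(n_t-n_s)=\int_s^t\!\!\int\nabla\phi\cdot(J-\delta\nabla n).
\end{equation}
For the truncated linear equations with Schwartz data, this follows by integrating
the Wigner equation in $\xi$. The operator
$N^{-1/2}(p\cdot\nabla\phi+\nabla\phi\cdot p)N^{-1/2}$ is compact. So
$\rho\mapsto\int\nabla\phi\cdot J_\rho$ is continuous in trace norm on sets of
states with bounded $\tr N\rho$. The identity thus passes to $S(t)\rho$, for every
state $\rho\in\EE$. It then holds for $\rho_t$ by \eqref{eq:inc}, because
$\tr\phi[\Phi,\rho_t]=0$. By truncation and mollification it extends to
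$\phi\in W^{1,\infty}$.

We have $\int\Phi_tn_t-\int\Phi_sn_s=\int(\Phi_t+\Phi_s)(n_t-n_s)$. Hence
\eqref{eq:cont} gives
\[
\frac12\frac d{dt}\int\Phi n=\int\nabla\Phi\cdot J-4\pi\delta\int n^2 .
\]
Let $\mathcal H=E+\frac\eps2\int\Phi n$. Since $0\le\eps\int\Phi n\le CE^{1/2}$ and
$E\ge1$, we have $E\le\mathcal H\le CE$. With \eqref{eq:dE},
\[
\frac{d^+\mathcal H}{dt}\le c_0(B-E)+CE^{1/2}\le C-c_1\mathcal H .
\]
As $\mathcal H$ is continuous, the lemma follows.
\end{proof}

\subsection{Exponential stability of the nonlinear equation}

\begin{proof}[Proof of Theorem~\ref{th:NL}]
Consider two solutions which are states of energy at most $2C_1$ for $t\ge t_1$.
Let $u(t)$ be their distance in $\EE$. Their difference and the nonlinear terms are
traceless. So \eqref{eq:gap} and \eqref{eq:bil} give
\[
u(t)\le Ce^{-\lambda(t-t_1)}u(t_1)
+C\eps\hbar^{-2}\int_{t_1}^te^{-\lambda(t-s)}u(s)\,ds .
\]
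Choose $\eps_0\le1$ with $C\eps_0\le\lambda/2$. By Gronwall's lemma,
\begin{equation}\label{eq:contr}
u(t)\le Ce^{-\lambda(t-t_1)/2}\qquad\text{for }t\ge t_1 .
\end{equation}
By Lemma~\ref{lem:abs}, a solution with initial energy $E_0$ has energy at most
$2C_1$ after the time $t_1=c_1^{-1}\log E_0$. Applying \eqref{eq:contr} to this
solution and to its time translates shows that it is Cauchy in $\EE$. Its limit
$G_\eps$ is a stationary state, of energy at most $C_1$.

Now compare an arbitrary solution with $G_\eps$, and put
$\lambda'=\min(c_1,\lambda/2)$. For $t\ge t_1$, \eqref{eq:contr} gives
$u(t)\le Ce^{-\lambda'(t-t_1)}\le CE_0e^{-\lambda't}$. For $t\le t_1$ the same
bound follows from Lemma~\ref{lem:abs}, because $E_0e^{-c_1t}\ge1$. In particular,
$G_\eps$ is the only stationary state in $\EE$.
\end{proof}

\section{Open problems}\label{sec:open}

Theorem~\ref{th:gap} does not cover $\nu=0$ when $\hbar>\hbar_0$. The Harnack
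inequality is still true there. However, its path has size $\theta^2/t^2$ for short
times, which is too large for Lemma~\ref{lem:short}.

Our constants can be computed, but they are far from sharp. It would be interesting
to find the asymptotics of the gap in a double well at low temperature, where
tunnelling competes with thermal activation.

The threshold in Theorem~\ref{th:NL} is proportional to $\hbar^2$, because of
\eqref{eq:bil}. We do not know whether it can be taken independent of $\hbar$, or
whether the stationary state remains unique for strong repulsion.

\appendix
\section{The classical limit for all times}\label{app}

We write $\Sch=\Sch(\R^{2d};\R)$.

\begin{lem}\label{lem:Op}
The map $\Op:\Sch\to\EE$ is continuous, uniformly in $\hbar\in(0,1]$.
\end{lem}

\begin{proof}
The standard trace class estimate for the Weyl calculus \cite[Chapter 9]{DS} reads
\[
\|\Op f\|_1\le C\sum_{|\alpha|\le2d+1}\|\partial^\alpha f\|_{L^1},
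\]
for real or complex $f$. In the variables of \eqref{eq:wig}, left and right
multiplication by $p$ become $-i\nabla_\eta\mp\frac{i\hbar}2\nabla_x$. Left and
right multiplication by a function $v$ of the position become multiplication by
$v(x\pm\hbar\eta/2)$. So each Schwartz seminorm of the Wigner function of
$K(\Op f)K$ is bounded by a seminorm of $f$, uniformly in $\hbar$. Finally,
$\|\Op f\|_\EE\le\|K(\Op f)K\|_1$ because $K\ge1$.
\end{proof}

Let $\PP_r^0$ be the semigroup of \eqref{eq:Kr} with $V=0$. It is given by
\eqref{eq:U} with $a=0$ and $\delta=0$. For $r\le1$, its Gaussian factor is at most
$\exp(-c(r^3|k_1|^2+r|k_2|^2))$, while $|(A_r^Tk)_2|\le r|k_1|+|k_2|$. This gives
the usual estimates for the Kolmogorov kernel:
\begin{equation}\label{eq:Kol}
\|\PP_r^0\dv_\xi\|_{L^1\to L^1}\le Cr^{-1/2},\qquad
\|\PP_r^0\dv_\xi\|_{H^b\to H^{b+1/4}}\le C_b\,r^{-7/8}\quad(b\in\R).
\end{equation}
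Let $\mathcal G$ be the generator of the Langevin diffusion, and let $\KK$ be
$\KK_n$ with $V$ in place of $V_n$. The computation of Lemma~\ref{lem:en} gives
$\mathcal G\KK\le C-c\KK$. Since $|\nabla_\xi\KK|^2\le C\KK$, we also have
$\mathcal G\KK^m\le C_m-c\KK^m$ for every integer $m\ge1$. So if $f\ge0$ has
moments of all orders, those of $f_t=\PP_tf$ are bounded uniformly in $t$. Solving
\eqref{eq:Kr} in Fourier variables, we get for $0\le s\le t$
\begin{equation}\label{eq:Duh}
f_t=\PP_s^0f_{t-s}+\int_0^s\PP_r^0\dv_\xi(f_{t-r}\nabla V)\,dr .
\end{equation}

\begin{lem}\label{lem:Sch}
If $f\ge0$ ranges over a bounded subset of $\Sch$, then $f_t$ is bounded in $\Sch$,
uniformly in $f$ and in $t\ge0$.
\end{lem}

\begin{proof}
Suppose that $f_t$ is uniformly bounded in $H^b$. This is true for $b=-d-1$. Take a
smooth partition of unity $\phi_j=\phi(\cdot-j)$, $j\in\mathbb Z^{2d}$, with $\phi$
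compactly supported. By the moment bounds, $\|\phi_jf_t\|_{H^{-d-1}}$ decays faster
than any power of $|j|$. By interpolation, so does $\|\phi_jf_t\|_{H^{b-1/8}}$.
Therefore $vf_t$ is uniformly bounded in $H^{b-1/8}$, for each smooth $v$ with
polynomially bounded derivatives.

Now use \eqref{eq:Duh} with $s=\min(t,1)$. The first term is $\PP^0_tf$ or
$\PP^0_1f_{t-1}$, and it is bounded in every Sobolev space. By \eqref{eq:Kol}, the
second term is bounded in $H^{b+1/8}$. By induction the bound holds for every $b$,
and the first paragraph supplies the weights.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{th:cl}]
(i) The curve $f_t$ is bounded in $\Sch$ and weakly continuous, so it is continuous
in $\Sch$. The operator $Y_t=\Op f_t$ solves \eqref{eq:QFP} with a source $e_t$. In
the variables of \eqref{eq:wig},
\[
\tilde e_t=\frac i\hbar\Big(V\big(x+\tfrac{\hbar\eta}2\big)-V\big(x-\tfrac{\hbar\eta}2\big)
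-\hbar\eta\cdot\nabla V(x)\Big)\tilde Y_t-\delta\Delta_x\tilde Y_t .
\]
This source is self-adjoint, and $\tr e_t=\int\tilde e_t(x,0)\,dx=0$. By Taylor's
formula, the bracket is $\hbar^3$ times a function whose derivatives are
polynomially bounded, uniformly in $\hbar$. Lemmas~\ref{lem:Op} and~\ref{lem:Sch},
together with \eqref{eq:Lind}, give
\[
\|e_t\|_\EE\le C_{\mathfrak B}(\hbar^2+\delta)\le C_{\mathfrak B}\,\delta .
\]
By uniqueness, $Y_t=S(t)Y_0+\int_0^tS(t-s)e_s\,ds$. By \eqref{eq:gap}, the integral
has norm at most $C_{\mathfrak B}\delta$. For the last claim of (i), take the
invariant density $f=f_\infty\in\Sch$ and let $t\to\infty$.

(ii) We use choice (II), so that $\theta\to0$. Fix $\epsilon>0$. Every $o(1)$ below
is uniform in $\rho$ and $t$ as $\delta\to0$.

By \eqref{eq:cut}, we can fix $\Lambda$ so that $\rho'=\Pi_\Lambda\rho\Pi_\Lambda$
is within $\epsilon$ of $\rho$ in $\TT$. By \eqref{eq:mom}, each moment of
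$h_{\rho'}\ge0$ is uniformly bounded. We apply Lemma~\ref{lem:short} with $X=0$ and
$n\to\infty$, and then \eqref{eq:Kol} and \eqref{eq:Duh}. They allow us to fix
$s\le\min(t_0,1)$ such that
\[
\|S(s)\rho'-S_0(s)\rho'\|_1\le\epsilon+o(1),\qquad
\|\PP_sh_{\rho'}-f\|_{L^1}\le\epsilon,\quad\text{where }f:=\PP_s^0h_{\rho'} .
\]
Each derivative of the characteristic function of $f$ is bounded by a fixed
Gaussian. So $f$ stays in a bounded subset of $\Sch$. The characteristic function
of $S_0(s)\rho'$ is that of $f$ multiplied by
$\exp(\hbar|A_s^Tk|^2/4-\delta s|k_1|^2)$. By Lemma~\ref{lem:Op},
$\|S_0(s)\rho'-\Op f\|_1=o(1)$.

For $t\ge s$, put $g=\PP_{t-s}f$. Part (i) gives $\|S(t-s)\Op f-\Op g\|_1=o(1)$.
Since $\Tp g=\Op(\psi_{\hbar/2}*g)$, Lemmas~\ref{lem:Op} and~\ref{lem:Sch} give
$\|\Op g-\Tp g\|_1=o(1)$. The maps $S(t)$, $\PP_t$, $\Tp$ and $\rho\mapsto h_\rho$
are contractions. Adding up the errors, we find
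\[
\sup_{t\ge t_0}\|S(t)\rho-\Tp(\PP_th_\rho)\|_1\le4\epsilon+o(1).\qedhere
\]
\end{proof}

\begin{thebibliography}{99}

\bibitem{AFN} A. Arnold, F. Fagnola, L. Neumann, Quantum Fokker--Planck models: the
Lindblad and Wigner approaches. In \emph{Quantum Probability and Related Topics},
World Scientific, 2008, 23--48.

\bibitem{AGG} A. Arnold, I. M. Gamba, M. P. Gualdani, S. Mischler, C. Mouhot,
C. Sparber, The Wigner--Fokker--Planck equation: stationary states and large time
behavior. \emph{Math. Models Methods Appl. Sci.} 22 (2012), 1250034.

\bibitem{ALMS} A. Arnold, J. L. L\'opez, P. A. Markowich, J. Soler, An analysis of
quantum Fokker--Planck models: a Wigner function approach. \emph{Rev. Mat.
Iberoam.} 20 (2004), 771--814.

\bibitem{AS} A. Arnold, C. Sparber, Quantum dynamical semigroups for diffusion
models with Hartree interaction. \emph{Comm. Math. Phys.} 251 (2004), 179--207.

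\bibitem{BP} H.-P. Breuer, F. Petruccione, \emph{The Theory of Open Quantum
Systems}. Oxford University Press, 2002.

\bibitem{CL} A. O. Caldeira, A. J. Leggett, Path integral approach to quantum
Brownian motion. \emph{Physica A} 121 (1983), 587--616.

\bibitem{CM} J. A. Ca\~nizo, S. Mischler, Harris-type results on geometric and
subgeometric convergence to equilibrium for stochastic semigroups. \emph{J. Funct.
Anal.} 284 (2023), 109830.

\bibitem{DVV} B. Demoen, P. Vanheuverzwijn, A. Verbeure, Completely positive maps
on the CCR-algebra. \emph{Lett. Math. Phys.} 2 (1977), 161--166.

\bibitem{DS} M. Dimassi, J. Sj\"ostrand, \emph{Spectral Asymptotics in the
Semi-Classical Limit}. Cambridge University Press, 1999.

\bibitem{Di} L. Di\'osi, On high-temperature Markovian equation for quantum
Brownian motion. \emph{Europhys. Lett.} 22 (1993), 1--3.

\bibitem{GZ} J. Galkowski, M. Zworski, Classical--quantum correspondence in
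Lindblad evolution. arXiv:2403.09345.

\bibitem{GM} S. Gammelmark, K. M{\o}lmer, Fisher information and the quantum
Cram\'er--Rao sensitivity limit of continuous measurements. \emph{Phys. Rev. Lett.}
112 (2014), 170401.

\bibitem{GMM} M. P. Gualdani, S. Mischler, C. Mouhot, Factorization of
non-symmetric operators and exponential $H$-theorem. \emph{M\'em. Soc. Math. Fr.}
153 (2017).

\bibitem{GW} A. Guillin, F.-Y. Wang, Degenerate Fokker--Planck equations: Bismut
formula, gradient estimate and Harnack inequality. \emph{J. Differential Equations}
253 (2012), 20--40.

\bibitem{HM} M. Hairer, J. C. Mattingly, Yet another look at Harris' ergodic
theorem for Markov chains. \emph{Progr. Probab.} 63 (2011), 109--117.

\bibitem{HN} F. H\'erau, F. Nier, Isotropic hypoellipticity and trend to
equilibrium for the Fokker--Planck equation with a high-degree potential.
\emph{Arch. Ration. Mech. Anal.} 171 (2004), 151--218.

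\bibitem{HRR} F. Hern\'andez, D. Ranard, C. J. Riedel, Classical correspondence
beyond the Ehrenfest time for open quantum systems with general Lindbladians.
\emph{Comm. Math. Phys.} 406 (2025).

\bibitem{Li} Z. Li, Long time quantum--classical correspondence for open systems in
trace norm. Preprint, 2024.

\bibitem{Lin} G. Lindblad, Brownian motion of a quantum harmonic oscillator.
\emph{Rep. Math. Phys.} 10 (1976), 393--406.

\bibitem{MSH} J. C. Mattingly, A. M. Stuart, D. J. Higham, Ergodicity for SDEs and
approximations: locally Lipschitz vector fields and degenerate noise.
\emph{Stochastic Process. Appl.} 101 (2002), 185--232.

\bibitem{MQT} S. Mischler, C. Qui\~ninao, J. Touboul, On a kinetic
FitzHugh--Nagumo model of neuronal network. \emph{Comm. Math. Phys.} 342 (2016),
1001--1042.

\bibitem{SCDM} C. Sparber, J. A. Carrillo, J. Dolbeault, P. A. Markowich, On the
long-time behavior of the quantum Fokker--Planck equation. \emph{Monatsh. Math.}
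141 (2004), 237--257.

\bibitem{Wa} F.-Y. Wang, Logarithmic Sobolev inequalities on noncompact Riemannian
manifolds. \emph{Probab. Theory Related Fields} 109 (1997), 417--424.

\bibitem{ZP} W. H. Zurek, J. P. Paz, Decoherence, chaos, and the second law.
\emph{Phys. Rev. Lett.} 72 (1994), 2508--2511.

\end{thebibliography}
\end{document}
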